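\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{prop}[Th]{Proposition}
\newtheorem{lem}[Th]{Lemma}
\newtheorem{cor}[Th]{Corollary}
\newtheorem{observation}[Th]{Observation}
\theoremstyle{definition}
\newtheorem{DEF}[Th]{Definition}
\newcommand{\Ga}{\Gamma}
\newcommand{\tbw}{{\textstyle\bigwedge}}
\newcommand{\tbv}{{\textstyle\bigvee}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\nb}{\operatorname{nb}}
\newcommand{\rT}{\mathrm T}
\newcommand{\krajicek}{Kraj\'{\i}\v{c}ek}

\begin{document}

\title{Tight bounds for cut-reduction on proof notations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how long proof notations must become when the cut formulae of a propositional derivation are simplified by $k\ge2$ levels. For a derivation of height $h$ with notations of $s$ bits, Aehlig and Beckmann obtain notations of length about $2_{k-1}(2h)\cdot s$. We show that $O(2_{k-2}(h)\cdot s)$ bits suffice, and that $\Omega(2_{k-2}(h-O(1))\cdot s)$ bits can be necessary. The lower bound holds for every reduction procedure, every notation system and every target rank, already for refutations of $3$-CNFs.

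Its main ingredient is an exponential depth hierarchy for Frege systems: for every $r$ there are $3$-CNFs which have polynomial size refutations of depth $r+1$ and need exponential size in depth $r$. It follows that the Bounded Arithmetic theory $\rT^{i+1}_2(\alpha)$ is not $\forall\Sigma^b_1(\alpha)$-conservative over $\rT^i_2(\alpha)$ for any $i\ge2$.
\end{abstract}

\section{Introduction and Related Work}

Gentzen's cut-elimination procedure pays one exponential in height for each level by which it simplifies the cut formulae. A very large derivation may nevertheless have short names for all its sub-derivations. Aehlig and Beckmann~\cite{AB} measured the length of such names, called \emph{notations}, for Mints' continuous cut-reduction. Write $2_0(x)=x$ and $2_{k+1}(x)=2^{2_k(x)}$. Their main bound says that if a derivation has height $h$ and notations of size $s$, then notations of size $2_{k-1}(2h)\cdot s$ suffice after $k$ reductions.

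We ask for the best bound which any procedure can achieve. For this question notations have to be measured in bits, with formulae and numerals counted. So we call a derivation \emph{$s$-bounded} if its sub-derivations and formulae can be named by strings of $s$ bits. Each symbol of a notation from~\cite{AB} then takes $O(s)$ bits, and their bound keeps its form. The \emph{rank} of a derivation is the largest depth of a cut formula, and its \emph{width} is the largest number of formulae in a sequent. Our main result consists of Theorems~\ref{th:upper} and~\ref{th:lower}.

\begin{quote}
Let $r\ge0$ and $k\ge2$. Every $s$-bounded derivation of height $h$ and rank at most $r+k$ can be replaced by a $(2_{k-2}(h)+1)(s+2)$-bounded derivation of rank at most $r$.

Conversely, there is a constant $c$ such that for all large $h$ some $3$-CNF has, for some $s$, an $s$-bounded refutation of height at most $h$ and rank at most $r+k$, but no $\frac1c\,2_{k-2}(h-c)\cdot s$-bounded refutation of rank at most $r$.
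\end{quote}

Thus one exponential can be removed from the bound of~\cite{AB}, and what remains is optimal up to constants. The saving comes from allowing wide sequents. If a notation has to list its end-sequent, we show that $2_{k-1}(h-O(1))\cdot s$ bits are needed for $k\ge3$. We make no claim of tightness for $k=1$, or for $s$ arbitrarily large compared with $h$.

\bigskip

The lower bound requires a separation of adjacent depths of Frege systems by formulae of fixed depth. The earlier results on this problem are the following.
\begin{itemize}
\item \krajicek~\cite{K94} separated depth $r$ from depth $r+1$ exponentially, using hypotheses whose depth grows with $r$; see also Beckmann and Buss~\cite{BB05}.
\item Impagliazzo and \krajicek~\cite{IK} obtained a separation for sets of clauses. The gap is superpolynomial, but only quasi-polynomial.
\item Skelley and Thapen~\cite{ST} characterised the $\forall\Sigma^b_1$-consequences of the theories $\rT^i_2$. They showed that if two adjacent relativised theories have the same such consequences, then so have all higher ones; see also~\cite{T}. A separation is known for $\rT^1_2(\alpha)$ and $\rT^2_2(\alpha)$~\cite{CK}.
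\end{itemize}
As far as we know, it has remained open whether narrow CNFs give more than a quasi-polynomial gap even between $\mathrm{Res}(\log)$ and constant depth Frege. We obtain an exponential gap for $3$-CNFs at every depth (Theorem~\ref{th:hierarchy}), and the $\forall\Sigma^b_1(\alpha)$-separation at every remaining level (Theorem~\ref{th:BA}).

\bigskip

The proof uses an operation $G\mapsto G^+$ on $3$-CNFs which raises the depth needed for a short refutation by one. First, each variable of $G$ is encoded by the position of an empty row in a table. A short conjunction cannot certify that a row is empty. This encoding needs long clauses. Second, each long clause is replaced by a layered system of pointers which leads to one of its true literals. We fill in these pointers at random, so that the choice of the literal is made at a single hidden layer, among many decoy paths. A switching lemma then shows that a DNF of small width over $G^+$ becomes a shallow decision tree over $G$.

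Several parts of the argument have predecessors. The upper bound is a short combination of ordinary cut-reduction with simulations due to \krajicek~\cite{K94} and Beckmann and Buss~\cite{BB05,BB19}. Sharing is used in a related way by Buss~\cite{B15} and by Pudl\'ak and Thapen~\cite{PT}. Section~\ref{sec:height} adapts the converse simulations and Gentzen's jump, which Beckmann~\cite{Be} used for Bounded Arithmetic. Our switching lemma follows the pattern of H\aa stad's~\cite{H} in Razborov's proof~\cite{R}, with substitutions in place of restrictions as in~\cite{RST}. Long random paths with missing edges appear in lower bounds for connectivity~\cite{BIP}. The passage from switching to refutations uses the ideas of evaluations~\cite{KPW,PBI} and of the width game~\cite{AD}. The new part is the operation $G^+$ and its analysis in Sections~\ref{sec:lift} and~\ref{sec:random}.

\section{Proof Systems}

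We write $[m]$ for $\{1,\dots,m\}$. Logarithms are binary. Implicit constants may depend on the ranks involved.

\begin{DEF}
Fix a set of \emph{atoms}, closed under an involution $\neg$. Atoms are formulae of rank $0$. If $X$ is a finite set of formulae, then $\tbw X$ and $\tbv X$ are formulae. Their rank is one more than the largest rank in $X$, and is $1$ if $X=\emptyset$. Negation is extended by de Morgan's laws, and $\neg X=\{\neg B:B\in X\}$. A \emph{sequent} is a finite set of formulae; commas denote unions.
\end{DEF}

\begin{DEF}
Fix a set of \emph{axioms}, each a set of atoms. A \emph{derivation} is a finite acyclic graph with a root from which all nodes can be reached. Each node $v$ carries a sequent $\Ga(v)$ and one of these inferences.
\begin{itemize}
\item Axiom: there is no premise, and $\Ga(v)$ includes an axiom.
\item $\tbw$: a formula $\tbw X\in\Ga(v)$ is principal. For each $B\in X$ there is a premise with minor formula $B$.
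\item $\tbv$: a formula $\tbv X\in\Ga(v)$ is principal. There is one premise, with a minor formula $B\in X$.
\item Cut on $C$: there are two premises, with minor formulae $C$ and $\neg C$.
\item Repetition: there is one premise and no minor formula.
\end{itemize}
Apart from its minor formula, the sequent of a premise must be included in $\Ga(v)$. A derivation \emph{of $\Ga$} is one whose root sequent is included in $\Ga$.

The \emph{rank} of a derivation is the largest rank of a cut formula, its \emph{height} is the length of a longest path, and its \emph{width} is $\max_v|\Ga(v)|$. Its \emph{size} is the number of nodes plus the number of distinct formulae, including sub-formulae and negations. It is \emph{$s$-bounded} if its size is at most $2^s$.
\end{DEF}

This is the semiformal system of~\cite{AB}, with finite connectives and with atoms added. The condition on premises is their local faithfulness. The notations reachable from a given notation therefore form such a graph, and a lower bound on the logarithm of the size applies to every notation system.

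We identify a branch of a decision tree with a partial assignment. A partial assignment \emph{forces} a property if all its total extensions have it.

\begin{DEF}
Let $F$ be a $3$-CNF. A \emph{refutation} of $F$ is a derivation of $\emptyset$ whose atoms are literals, and whose axioms are the sets $\{p,\neg p\}$ and the clauses of $F$.

A Boolean function $f$ is \emph{$t$-valid over $F$} if there is a decision tree of depth at most $t$ in which each branch forces $f=1$ or falsifies a clause of $F$. In a \emph{$t$-local refutation} of $F$ the atoms are Boolean functions with decision trees of depth at most $t$. Its axioms are the sets of at most three atoms whose disjunction is $t$-valid over $F$.
\end{DEF}

In a refutation of rank $r$ every formula has rank at most $r$. So these refutations form the usual depth $r$ Frege system in sequent form, and rank $0$ is resolution. Every refutation is $3$-local. Local refutations also cover an extra bottom level of small fan-in, as in $\mathrm{Res}(\log)$.

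\begin{DEF}
A \emph{multicut on $X$} infers $\Ga$ from $\Ga,X$ and the sequents $\Ga,\neg B$ for $B\in X$. It abbreviates $|X|$ cuts, or a repetition if $X=\emptyset$. A derivation has \emph{$\ell$ rounds} if its height is $\ell$ when multicuts are counted as single inferences.
\end{DEF}

\begin{observation}\label{obs:basic}
\begin{enumerate}
\item Each identity $A,\neg A$ has a cut-free derivation of width $2$, polynomial size, and height at most twice the rank of $A$.
\item For $Y\subseteq X$, the sequent $\Ga,\tbv X$ follows from $\Ga,Y$ in $O(1)$ rounds.
\item From the sequents $\neg B,X_{a+1}$, for $a<m$ and $B\in X_a$, we obtain $\neg B,X_m$ for all $B\in X_0$ in $\lceil\log m\rceil$ rounds, using polynomially many multicuts on the sets $X_a$.
\end{enumerate}
\end{observation}
\begin{proof}
The first claim follows by induction on $A$. For the second use a multicut on $Y$. For the third, treat the two halves of the sequence recursively and join them by multicuts on the middle set.
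\end{proof}

\section{Cut-reduction with sharing}

We show that the last two levels of cuts can be removed at the price of a factor $O(h)$ in the length of notations. No construction in this section introduces new formulae.

\begin{lem}\label{lem:inv}
Let $C=\tbw X$. A derivation of $\Ga,C$ yields one of $\Ga,B$ for each $B\in X$. A derivation of $\Ga,\neg C$ yields one of $\Ga,\neg X$. Neither the rank nor the number of nodes increases, and trees remain trees.
\end{lem}
\begin{proof}
In the first case delete $C$ from every sequent and add $B$ to every sequent. An inference with principal formula $C$ becomes a repetition of its premise for $B$. In the second case delete $\neg C$ and add $\neg X$ everywhere. An inference with principal formula $\neg C$ becomes a repetition.
\end{proof}

\begin{lem}\label{lem:two}
An $s$-bounded derivation of height $h$ and rank at most $r+2$ yields an $(h+1)(s+2)$-bounded derivation of the same sequent of rank at most $r$. It is enough that the given derivation has at most $2^s$ formulae.
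\end{lem}
\begin{proof}
Put $N=2^s$, which bounds the fan-in of every formula.

First we construct, by induction on $h$, a tree of rank at most $r+1$ with at most $(2N+1)^h$ nodes. Suppose the last inference is a cut on $\tbw X$ of rank $r+2$ with conclusion $\Ga$. The induction hypothesis and Lemma~\ref{lem:inv} give trees for $\Ga,\neg X$ and for each $\Ga,B$ with $B\in X$. We join them by a multicut, and obtain at most $(N+1)(2N+1)^{h-1}+N\le(2N+1)^h$ nodes. Any other last inference is retained.

Next we remove the cuts of rank $r+1$ from this tree, working from the leaves to the root. Give $\tbw$-nodes weight $N$ and all other nodes weight $1$. Consider a cut on $C=\tbw X$ with conclusion $\Ga$, whose premises already have disjoint derivations $d_0$ of $\Ga,C$ and $d_1$ of $\Ga,\neg C$, of rank at most $r$. Invert $d_1$ to a derivation $d_1'$ of $\Ga,\neg X$. In every sequent of $d_0$ delete $C$ and then add $\Ga$. Replace each inference of $d_0$ with principal formula $C$ by a multicut on $\neg X$, always using the same copy of $d_1'$ as the additional premise. This derives $\Ga$ with rank at most $r$. A node of weight $N$ is replaced by at most $N$ nodes of weight $1$, so the total weight does not increase.

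The final size is at most $N(2N+1)^h+N\le2^{(h+1)(s+2)}$.
\end{proof}

\begin{Th}\label{th:upper}
Let $r\ge0$ and $k\ge2$. An $s$-bounded derivation of height $h$ and rank at most $r+k$ yields a $(2_{k-2}(h)+1)(s+2)$-bounded derivation of the same sequent, from the same axioms, of rank at most $r$.
\end{Th}
\begin{proof}
Ordinary cut-reduction lowers a positive rank by one and turns height $h$ into height at most $2^h$, without new formulae~\cite[Section~6]{AB}. Here cuts on atoms are simply retained; the axioms cause no difficulty because they contain only atoms. Apply this $k-2$ times, and then apply Lemma~\ref{lem:two}.
\end{proof}

\section{Derivations of small height}\label{sec:height}

We now go in the opposite direction and use additional rank to reduce the height. Fix a refutation, ordinary or $t$-local, of rank at most $r$ and size $S$, with $\ell\ge1$ rounds. All derivations in this section use the same atoms and axioms. Call a derivation \emph{simple} if it has height and width $O(1)$ and size $S^{O(1)}$.

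\begin{lem}\label{lem:pack}
Let $\Ga$ be inferred from the sequents $\Ga_i$ by one inference or multicut of the refutation, and let $\Sigma$ contain at most one formula. Then $\Sigma,\tbv\Ga$ has a simple derivation of rank at most $r+1$ from the sequents $\Sigma,\tbv\Ga_i$.
\end{lem}
\begin{proof}
Let $M_i$ be the minor formula of the premise $\Ga_i$, if there is one. For the first premise of a multicut on $X$ let $M_i=\tbv X$. We derive $\tbw\neg\Ga_i,\tbv\Ga,M_i$ from identities by $\tbv$-inferences and one $\tbw$-inference. A cut gives $\Sigma,\tbv\Ga,M_i$. Now carry out the original inference. For a multicut, introduce $\tbw\neg X$ and cut it against $\tbv X$. Finally absorb the principal formula, or the at most three atoms of the axiom, into $\tbv\Ga$ by $\tbv$-inferences.
\end{proof}

\begin{cor}\label{cor:pack}
There is a refutation of rank at most $r+1$, width $O(1)$, size $S^{O(1)}$ and height $O(\ell)$.
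\end{cor}
\begin{proof}
Apply Lemma~\ref{lem:pack} at every node with $\Sigma=\emptyset$. Cut the resulting $\tbv\emptyset$ against $\tbw\emptyset$, which needs no premises.
\end{proof}

\begin{prop}\label{prop:jump}
Fix $i\ge1$. If $\ell\le2_i(h)$, there is a refutation of rank at most $r+1+i$, width $O(1)$, size $S^{O(1)}$ and height at most $h+O(1)$.
\end{prop}
\begin{proof}
A \emph{ladder} of length $\ell$ and rank $R$ is a sequence of conjunctions $A_0,\dots,A_\ell$ of rank at most $R$, with simple derivations of rank at most $R$ of $A_0$, of $\neg A_\ell$, and of each sequent $\neg A_a,A_{a+1}$.

Let $A_a$ be the conjunction of the formulae $\tbv\Ga(v)$ over all nodes $v$ derived in at most $a$ rounds. This is a ladder of rank $r+2$. Indeed, $A_0$ and the steps follow from Lemma~\ref{lem:pack}, with $\Sigma=\emptyset$ and $\Sigma=\{\neg A_a\}$ respectively, and $\neg A_\ell$ has the disjunct $\tbw\emptyset$.

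Any ladder $A_a=\tbw X_a$ of length $\ell$ and rank $R$ gives one of length $\lceil\log\ell\rceil$ and rank $R+1$. To see this, read indices above $\ell$ as $\ell$ and put
\[
I_{a,B}=\tbv(\neg X_a\cup\{B\}),\qquad
A'_b=\tbw\{I_{a,B}:a\le\ell,\ B\in X_{a+2^b}\}.
\]
The following sequents have simple cut-free derivations:
\[
\neg A'_b,\neg A_a,A_{a+2^b};\qquad A_a,I_{a,B};\qquad
\neg A_{a+2^b},I_{a,B}\quad(B\in X_{a+2^b}).
\]
For the first, decompose $A_{a+2^b}$, choose the disjunct $\neg I_{a,B}$ for each conjunct $B$, and decompose that. The other two are immediate. By the last two, $\Sigma,A'_b$ follows from the sequents $\Sigma,\neg A_a,A_{a+2^b}$, for $a\le\ell$, by two layers of cuts and one $\tbw$-inference. This gives $A'_0$. Together with two instances of the first sequent it gives $\neg A'_b,A'_{b+1}$. The first sequent with $a=0$ also gives $\neg A'_{\lceil\log\ell\rceil}$.

After $i-1$ such steps we have a ladder of rank $r+1+i$ and length at most $2^h$. A balanced tree of cuts turns it into the required refutation.
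\end{proof}

\section{Lifting a contradiction}\label{sec:lift}

Let $|F|$ be the number of variables plus the number of clauses of $F$. Clauses are non-empty. A $3$-CNF is \emph{sparse} if each variable occurs in at most three clauses. For a $3$-CNF $F$, we obtain a sparse one, $F^\circ$, by replacing the occurrences of each variable $v$ by distinct copies $v=v_1,\dots,v_m$ and adding the clauses $\{\neg v_i,v_{i+1}\}$, with indices modulo $m$.

In this section and the next, $G$ is a sparse $3$-CNF with variable set $V$, and
\[
N=|G|,\qquad L=2^{194}N^3,\qquad W=8L^3.
\]

\begin{DEF}
For $v\in V$ take \emph{shift variables} $\sigma_{v,a,d}$, where $a\in[L]$ and $d\in\ZZ_L$. A \emph{row} is a triple $\rho=(v,a,u)$ with $0\le a\le L$ and $u\in\ZZ_L$; we call $a$ its layer. It has a set $M_\rho=\{\mu_{\rho,i}:i\in[L]\}$ of \emph{mark variables}. Let $R(v)$ consist of the rows $(v,L,u)$ with $u$ odd, and $R(\neg v)$ of those with $u$ even. The CNF $H$ has the following clauses, for all values of the indices.
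\begin{enumerate}
\item[(H1)] $\{\sigma_{v,a,d}:d\in\ZZ_L\}$.
\item[(H2)] $\{\neg\mu_{(v,0,0),i}\}$.
\item[(H3)] $\{\neg\sigma_{v,a,d},\neg\mu_{(v,a,u+d),i}\}\cup M_{(v,a-1,u)}$.
\item[(H4)] $M_{\rho_1}\cup\dots\cup M_{\rho_m}$, where $\{\lambda_1,\dots,\lambda_m\}$ is a clause of $G$ or has the form $\{v,\neg v\}$, and $\rho_i\in R(\neg\lambda_i)$ for each $i$.
\end{enumerate}
\end{DEF}

So an empty row travels through the layers as the shifts prescribe. Its parity in the last layer is the value of $v$. Each clause of $H$ has at most $3L$ literals.

\begin{DEF}
The \emph{wire} of a clause $K=\{z_1,\dots,z_m\}$ of $H$ has its own new variables $q_{a,e,j}$. Here $0\le a\le L$ and $e\in[W]$, with $j\in[W]$ if $a<L$ and $j\in[m]$ if $a=L$. Its clauses are
\[
\{q_{0,1,1}\},\qquad
\{\neg q_{a,e,j},q_{a,e,j+1},q_{a+1,j,1}\}\ \ (a<L),\qquad
\{\neg q_{L,e,j},q_{L,e,j+1},z_j\},
\]
where a variable whose last index is out of range is omitted. The $3$-CNF $G^+$ is the union of the wires of all clauses of $H$.
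\end{DEF}

We think of $(a,e)$ as a \emph{cell} holding a number, and of $q_{a,e,j}$ as saying that this number is at least $j$. A cell holding $0$ is \emph{idle}. The clauses say that $(0,1)$ is not idle, and that a cell which is not idle points to such a cell in the next layer or, in layer $L$, to a true literal of $K$.

\begin{lem}\label{lem:liftupper}
If $G$ has a refutation of rank at most $r$ and size $S$ with $\ell$ rounds, then $G^+$ has one of rank at most $r+1$ and size $(SN)^{O(1)}$ with $O(\ell+\log N)$ rounds.
\end{lem}
\begin{proof}
Order the variables of the wire of $K$ lexicographically. Let $X_a$ consist of $K$ and all but the first $a$ of these variables. Each sequent $\neg B,X_{a+1}$ with $B\in X_a$ includes an axiom. By Observation~\ref{obs:basic}(3) we can derive $K$ in $O(\log N)$ rounds. So all clauses of $H$ are available.

Put $E_\rho=\tbw\neg M_\rho$, and $\lambda^\sharp=\{E_\rho:\rho\in R(\lambda)\}$ for a literal $\lambda$ of $G$. From (H2) we get $E_{(v,0,0)}$. From (H3) we get $\neg\sigma_{v,a,d},\neg E_{(v,a-1,u)},E_{(v,a,u+d)}$. A multicut with (H1) gives $\neg E_{(v,a-1,u)},\{E_{(v,a,u')}:u'\in\ZZ_L\}$. Observation~\ref{obs:basic}(3) now yields
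\begin{equation}\label{eq:exist}
v^\sharp,(\neg v)^\sharp
\end{equation}
in $O(\log N)$ rounds. Each clause (H4) yields
\begin{equation}\label{eq:excl}
\neg E_{\rho_1},\dots,\neg E_{\rho_m}.
\end{equation}
Consequently we can pass in either direction between
\begin{equation}\label{eq:convert}
\Ga,\lambda^\sharp\qquad\text{and the family}\qquad
\Ga,\neg E_\rho\quad(\rho\in R(\neg\lambda)).
\end{equation}
From left to right use a multicut on $\lambda^\sharp$ with the sequents \eqref{eq:excl} for $\{v,\neg v\}$. From right to left use a multicut on $(\neg\lambda)^\sharp$ with \eqref{eq:exist}. All of this has rank $1$.

Translate the given refutation as follows. A literal $\lambda$ which is a member of a sequent or of a disjunction is replaced by all members of $\lambda^\sharp$. A literal $\lambda$ which is a member of a conjunction is replaced by all $\neg E_\rho$ with $\rho\in R(\neg\lambda)$. On compound formulae this commutes with negation and raises the rank by at most one.

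An axiom $\{v,\neg v\}$ becomes \eqref{eq:exist}. The translation of a clause of $G$ follows from \eqref{eq:excl} by at most three applications of \eqref{eq:convert}. For a $\tbv$-inference whose minor formula is a literal use Observation~\ref{obs:basic}(2). For a $\tbw$-inference apply \eqref{eq:convert} to the premises whose minor formulae are literals. For a cut on a literal apply \eqref{eq:convert} to one premise, and then a multicut. All other inferences keep their form. Each inference thus costs $O(1)$ rounds and polynomial size.
\end{proof}

\begin{DEF}
Let $F_0=F_0(n)$ be the $3$-CNF form of the ordering principle. It has variables $x_{ab}$ for distinct $a,b\in[n]$, and clauses $\{\neg x_{ab},\neg x_{ba}\}$ and $\{\neg x_{ab},\neg x_{bc},x_{ac}\}$. It also has the clauses $\{x_{ab}:a\ne b\}$ for $b\in[n]$, each split into a chain of $3$-clauses by new variables in the usual way. Put $F_{j+1}=(F_j^\circ)^+$.
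\end{DEF}

Bonet and Galesi~\cite{BG} proved that every resolution refutation of $F_0(n)$, which they call $\mathit{MGT}_n$, contains a clause with $\Omega(n)$ literals. For fixed $j$, both $|F_j|$ and $|F_j^\circ|$ lie between $\Omega(n^2)$ and $n^{O(1)}$.

\begin{cor}\label{cor:easy}
For fixed $j$, the formula $F_j(n)$ has a refutation of rank at most $j$ and size $n^{O(1)}$ with $O(n)$ rounds.
\end{cor}
\begin{proof}
For $j=0$ we use St\aa lmarck's refutation, as in~\cite{BG}. Let $C_m(b)=\{x_{ab}:a\le m,\ a\neq b\}$. The clauses $C_n(b)$ are recovered in $O(n)$ rounds. For $b<m$, a multicut on $C_m(m)$ gives $\neg x_{mb},C_{m-1}(b)$, and a cut with $C_m(b)$ gives $C_{m-1}(b)$. Finally $C_1(1)=\emptyset$.

The clauses of $F$ follow from $F^\circ$ in $O(\log|F|)$ rounds by Observation~\ref{obs:basic}(3). So Lemma~\ref{lem:liftupper} provides the induction step.
\end{proof}

\section{Random substitutions}\label{sec:random}

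We define a random map $\Phi$ from assignments $x\in\{0,1\}^V$ to partial assignments for $G^+$. All random choices are uniform and independent. They are made once, and do not depend on $x$.

\begin{DEF}[Values for $H$]
For each $v\in V$ choose shifts $d_1,\dots,d_L\in\ZZ_L$ subject to having an even sum, a layer $\theta_v\in[L]$, an odd residue $\Delta\in\ZZ_L$, and an index $\kappa(a,u)\in[L]$ for each row $(v,a,u)$.

For $b\in\{0,1\}$ obtain $d^b_1,\dots,d^b_L$ by adding $b\Delta$ to $d_{\theta_v}$, and put $c^b_a=d^b_1+\dots+d^b_a$. The assignment $y_v^b$ makes $\sigma_{v,a,d}$ true iff $d=d^b_a$. It makes $\mu_{(v,a,u),i}$ true iff $u\ne c^b_a$ and $i=\kappa(a,u)$. Let $y(x)$ be the union of the assignments $y_v^{x_v}$.
\end{DEF}

In layer $a$ exactly the row $c^b_a$ is empty, and $c^b_L$ has parity $b$. Hence $y(x)$ satisfies all clauses of $H$, except possibly clauses (H4) which come from a clause of $G$ false under $x$.

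\begin{DEF}[Values for the wires]
Let $K=\{z_1,\dots,z_m\}$ be a clause of $H$. Its set of \emph{names} is $\{0\}\cup([m]\times([L]\cup\{*\}))$, which has at most $4L^2$ elements. Choose a layer $\theta\in[L]$, and for each $a\in[L]$ an injection $\eta_a$ of the names into $[W]$. This determines the following disjoint sequences of cells.
\begin{itemize}
\item The \emph{stem} consists of $(0,1)$ and the cells $(a,\eta_a(0))$ for $1\le a<\theta$.
\item For $i\in[m]$ and $b\in[L]$, the \emph{track} $(i,b)$ consists of the cells $(a,\eta_a(i,b))$ for $b\le a\le L$.
\item For $i\in[m]$, the \emph{spare track} $(i,*)$ consists of the cells $(a,\eta_a(i,*))$ for $\theta\le a\le L$.
\end{itemize}
To \emph{switch on} a track $(i,b)$ or $(i,*)$ means to let each of its cells point to the next one, and to put $i$ into the last.

Given $x$, let $I$ be the set of $i$ for which $z_i$ is true under $y(x)$. Each cell of the stem but the last points to the next one. Switch on all tracks $(i,b)$ with $i\in I$ and $b\in[L]$. If $I\neq\emptyset$, let $i_0=\min I$, let the last cell of the stem point to the first cell of the track $(i_0,\theta)$, and switch on $(i_0,*)$. If $I=\emptyset$, the last cell of the stem is \emph{undefined}. All remaining cells are idle.

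The partial assignment $\Phi(x)$ extends $y(x)$ by making $q_{a,e,j}$ true iff the cell $(a,e)$ holds a number at least $j$. The variables of an undefined cell are undefined. Setting them to $0$ gives a total assignment $\bar\Phi(x)$.
\end{DEF}

The spare track takes the place of the track used by the stem. This is what hides $\theta$.

A \emph{scope} is a singleton $\{v\}\subseteq V$ or the variable set of a clause of $G$. Each variable $p$ of $G^+$ has a scope $J_p$. For a shift or mark variable of $v$ it is $\{v\}$. For a variable of the wire of $K$ it is the set of those $v$ whose shift or mark variables occur in $K$. The value of $p$ in $\Phi(x)$ depends only on the restriction of $x$ to $J_p$. We call $p$ \emph{sensitive} if this value is not the same for all $x$, counting ``undefined'' as a value.

\begin{observation}\label{obs:sound}
Let $p$ be a wire variable which is undefined in $\Phi(x)$, or occurs in a clause of $G^+$ false under $\bar\Phi(x)$. Then $x$ falsifies a clause of $G$ with variable set $J_p$. Moreover, every clause of $G^+$ contains a wire variable.
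\end{observation}
\begin{proof}
If $y(x)$ satisfies $K$, the wire of $K$ is fully defined and satisfied.
\end{proof}

For $U\subseteq V$, the \emph{view} $\mathcal V(x,U)$ is the restriction of $\Phi$ to the assignments which agree with $x$ outside $U$.

\begin{lem}\label{lem:hide}
Fix $x$, $U$ and a variable $p$ with $J_p\cap U=\emptyset$. Conditioned on any value of $\mathcal V(x,U)$ in which $p$ is defined at $x$, the probability that $p$ is sensitive is at most $3/L$.
\end{lem}
\begin{proof}
We condition on more information, namely on
\begin{enumerate}
\item all choices for $v\in U$, and the assignments $y_v^{x_v}$ for $v\notin U$;
\item all choices for the wires of which $p$ is not a wire variable;
\item the contents at $x$ of the remaining wire, if there is one.
\end{enumerate}
These data determine the view, since $J_p\cap U=\emptyset$. It suffices to prove the bound for each of their values. Once (1) is fixed, (2) and (3) are conditions on the choices for the wires only. So for $v\notin U$ the choices for $v$ are conditioned only on $y_v^b$, where $b=x_v$.

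\medskip\noindent
\textbf{Variables of $H$.} Let $v\notin U$. Whatever $\theta_v$ and $\Delta$ are, the vector $(d^b_a)_a$ is uniform among those whose sum has parity $b$. Hence $\theta_v$, $\Delta$ and the indices $\kappa(a,c_a^b)$ are still uniform given $y_v^b$. A variable $\sigma_{v,a,d}$ is sensitive only if $\theta_v=a$. A variable $\mu_{(v,a,u),i}$ with $u=c^b_a$ is sensitive only if $\kappa(a,u)=i$. With $u\ne c^b_a$ it is sensitive only if $u=c^b_a+(-1)^b\Delta$. In each case the probability is at most $2/L$.

\medskip\noindent
\textbf{Wire variables.} Let $p$ belong to a cell in layer $a$ of the wire of $K$. The set $I$ is fixed by (1).

Suppose the cell is idle at $x$. Then $p$ is sensitive only if $a\ge1$ and the cell is the image under $\eta_a$ of a name not in use in this layer at $x$. Given also $\theta$, these names are placed uniformly among the idle cells. The probability is at most $4L^2/(W-4L^2)\le1/L$.

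Suppose the cell is defined and not idle. If $I=\emptyset$, it lies on the stem and is not its last cell, so $p$ is not sensitive. Let $I\ne\emptyset$. Then the contents of the wire form a family of disjoint paths. One runs from $(0,1)$ to a cell of layer $L$ holding $i_0$. For each $i\in I$ and $b\in[L]$ there is exactly one further path, which starts in layer $b$ and ends in a cell holding $i$. For $(i,b)=(i_0,\theta)$ this is the spare track, and otherwise it is the track $(i,b)$. For every value of $\theta$, the family is uniformly distributed among all families of this description, because the $\eta_a$ are uniform injections. Thus $\theta$ is still uniform given (3).

Let the path through our cell end in $i$. If it starts at $(0,1)$, then $p$ is sensitive only if $\theta=a+1$ or the variable of $z_i$ is sensitive. If it starts in a layer $b\ge1$, then $p$ is sensitive only if $\theta=b$ or the variable of $z_i$ is sensitive. That variable belongs to some $v\notin U$. So in both cases the probability is at most $1/L+2/L$.
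\end{proof}

A \emph{term} is a conjunction of literals. A partial assignment satisfies it if all its literals are defined and true.

\begin{Th}[Switching]\label{th:switch}
Let $D$ be a set of terms over the variables of $G^+$, each with at most $N$ literals, and let $t\ge1$ be an integer. With probability greater than $1-N^{-t}$ there is a decision tree over $V$ of depth at most $147t$ with the following property. Each branch either forces that $\Phi(x)$ satisfies no term of $D$, or forces that it satisfies one particular term of $D$.
\end{Th}
\begin{proof}
Order $D$. For $S\subseteq V$ let $\nb(S)$ be the union of all scopes which meet $S$. As $G$ is sparse, $|\nb(S)|\le7|S|$.

\medskip\noindent
\textbf{The tree.} We proceed in stages $j=1,2,\dots$. Let $Q_{j-1}$ be the set of variables queried before stage $j$. Let $\tau_j$ be the first term which is satisfied by $\Phi(\xi_j)$ for some total extension $\xi_j$ of the answers so far, and fix such a $\xi_j$. If there is none, stop. Let $P_j$ be the set of sensitive variables $p$ of $\tau_j$ with $J_p\not\subseteq Q_{j-1}$. If $P_j=\emptyset$, stop; the answers then force $\tau_j$ to be satisfied. Otherwise put $S_j=\bigcup_{p\in P_j}J_p$ and query all new variables of $\nb(S_j)$. It remains to bound the depth.

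\medskip\noindent
\textbf{Records.} Consider a branch with $m$ completed stages and answers $\pi$ on $Q_m$. A scope which meets $S_l$ is included in $Q_l$. Hence $S_1,\dots,S_m$ are pairwise disjoint. Among the scopes $J_p$ with $p\in P_j$ choose a maximal pairwise disjoint family $J_{j,1},\dots,J_{j,g_j}$. By maximality,
\[
S_j\subseteq\nb(J_{j,1}\cup\dots\cup J_{j,g_j}),
\]
and the set on the right has at most $21g_j$ elements. With $g=\sum_jg_j$ we get $|Q_m|\le147g$.

The \emph{record} of the branch consists of the scopes $J_{j,i}$, the sets $S_j$, the restrictions of $\xi_j$ to $S_j$, and $\pi$. We count the records with a given $g$ which arise for some $\Phi$. There are at most $N^g$ sequences of scopes and $2^g$ divisions into stages. There are then at most $2^{21g}$ choices for the sets $S_j$, at most $2^{21g}$ for the restrictions, and at most $2^{147g}$ for $\pi$. This gives at most $(2^{190}N)^g$ records.

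\medskip\noindent
\textbf{The probability of a record.} Fix a record. For $j\le m$ let $x^{(j)}$ be the assignment which equals $\xi_l$ on $S_l$ for all $l\ge j$, equals $\pi$ on the rest of $Q_m$, and is $0$ elsewhere. It depends only on the record. Let $\mathcal E_{j,i}$ be the event that $\Phi(x^{(j)})$ satisfies some term of $D$, and that the first such term contains a sensitive variable with scope $J_{j,i}$.

If the record arises, all these events hold. Indeed, every $\xi_l$ with $l\ge j$ agrees with $\pi$ on $Q_{j-1}$. So $x^{(j)}$ extends the answers given before stage $j$, and $\Phi(x^{(j)})$ satisfies no term before $\tau_j$. Further, $x^{(j)}$ agrees with $\xi_j$ on $Q_{j-1}\cup S_j$, which includes the scopes of all sensitive variables of $\tau_j$. So $\Phi(x^{(j)})$ satisfies $\tau_j$.

Order the pairs $(j,i)$ lexicographically and put
\[
U_{j,i}=S_1\cup\dots\cup S_{j-1}\cup J_{j,1}\cup\dots\cup J_{j,i-1}.
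\]
These sets increase, and $U_{j,i}$ is disjoint from $J_{j,i}$. For $l\le j$ the assignment $x^{(l)}$ agrees with $x^{(1)}$ outside $U_{j,i}$. Hence the view $\mathcal V(x^{(1)},U_{j,i})$ determines the first term satisfied by $\Phi(x^{(l)})$. It also determines which variables with scope inside $U_{j,i}$ are sensitive. It therefore decides all events before $\mathcal E_{j,i}$, and it determines the term to which $\mathcal E_{j,i}$ refers. This term has at most $N$ variables with scope $J_{j,i}$. They are defined at $x^{(j)}$, and hence at $x^{(1)}$. By Lemma~\ref{lem:hide}, the probability of $\mathcal E_{j,i}$ given the view is at most $3N/L$. So the record arises with probability at most $(3N/L)^g$.

\medskip
A branch longer than $147t$ has $g>t$. The probability that there is one is at most
\[
\sum_{g>t}\bigl(3\cdot2^{190}N^2/L\bigr)^g\le\sum_{g>t}(2N)^{-g}<N^{-t}.\qedhere
\]
\end{proof}

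\section{Size Bounds}

Each lifting allows us to replace one level of connectives by decision trees.

\begin{DEF}
Fix a local refutation. An \emph{$(i,T)$-evaluation} of it over a $3$-CNF $F$ assigns to each of its formulae $A$ of rank at most $i$ a Boolean function $[A]$ of the variables of $F$, with a decision tree of depth at most $T$. We require $[\neg A]=\neg[A]$ and the following, for all disjunctions $\tbv X$ in the domain.
\begin{enumerate}
\item[(E1)] For each axiom used, the disjunction of the functions assigned to its atoms is $T$-valid over $F$.
\item[(E2)] For $B\in X$, the implication $[B]\to[\tbv X]$ is $T$-valid over $F$.
\item[(E3)] There is a decision tree of depth at most $T$ in which each branch forces $[\tbv X]=0$, or forces $[B]=1$ for one particular $B\in X$.
\end{enumerate}
\end{DEF}

\begin{lem}\label{lem:eval}
Fix $j$, let $n$ be large, and let $t\le n$. A $t$-local refutation of $F_j(n)$ of size at most $n^t$ has an $(i,147^it)$-evaluation over $F_{j-i}(n)$ for each $i\le j$.
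\end{lem}
\begin{proof}
For $i=0$ let every atom be its own value. Suppose we have an $(i,T)$-evaluation over $F_{j-i}=G^+$, where $G=F_{j-i-1}^\circ$ and $T=147^it$. For each disjunction $A=\tbv X$ of rank $i+1$, let $D_A$ consist of all accepting branches of the trees for $[B]$, $B\in X$, read as terms. For large $n$ we have $T\le N$ and $n^t\le N^T$. So we can fix a $\Phi$ for which the conclusion of Theorem~\ref{th:switch} holds, with depth $147T$, for all $D_A$ at once.

For $B$ of rank at most $i$ put $[B]'(x)=[B](\bar\Phi(x))$. We simulate a tree over $G^+$ by querying the whole scope $J_p$ whenever it queries $p$. This at most triples the depth and preserves (E3). By Observation~\ref{obs:sound}, if the simulated branch falsifies a clause of $G^+$, then the simulating branch falsifies a clause of $G$. So (E1) and (E2) are preserved too.

For $A=\tbv X$ of rank $i+1$ let $[A]'(x)=1$ iff $\Phi(x)$ satisfies a term of $D_A$, and put $[\neg A]'=\neg[A]'$. The tree from Theorem~\ref{th:switch} computes $[A]'$ and shows (E3). For (E2), simulate the tree for $[B]$. If it rejects, we have forced $[B]'=0$. If it accepts and all variables on its branch are defined in $\Phi(x)$, we have forced $[A]'=1$. If one of them is undefined, we have falsified a clause of $G$, by Observation~\ref{obs:sound}.

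This is an $(i+1,147T)$-evaluation over $G$. Identifying all copies of each variable turns the clauses of $G$ into clauses of $F_{j-i-1}$ or tautologies, and so gives an evaluation over $F_{j-i-1}$.
\end{proof}

\begin{prop}\label{prop:narrow}
For each $j\ge0$ there is $\gamma>0$ such that the following holds for large $n$. If $F_j(n)$ has a $t$-local refutation of rank at most $j$, width at most $w$ and size at most $n^t$, then $wt\ge\gamma n$.
\end{prop}
\begin{proof}
We may assume $t\le n$. Take a $(j,T)$-evaluation over $F_0$ with $T=147^jt$. It covers all formulae of the refutation. Fix a tree for each $[A]$, using the same tree with opposite labels for $[\neg A]$. By~\cite{BG} there is $w_0=\Omega(n)$ such that $F_0$ has no resolution refutation with clauses of at most $w_0$ literals. We show that $(w+2)T>w_0$. Suppose not.

Call a partial assignment \emph{safe} if it falsifies no clause which resolution derives from $F_0$ using clauses of at most $w_0$ literals. The empty assignment is safe, and so is any restriction of a safe assignment. A safe assignment $\beta$ to fewer than $w_0$ variables extends safely to any further variable. Otherwise the two extensions would falsify two derivable clauses, whose resolvent is falsified by $\beta$ and so has fewer than $w_0$ literals. Hence a safe assignment to at most $wT$ variables can be extended safely along any two trees of depth at most $T$.

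Say that $\beta$ \emph{rejects} $A$ if it includes a rejecting branch of the tree for $[A]$. Call a node $v$ \emph{bad} if some safe assignment rejects all formulae of $\Ga(v)$. The root is bad. We show that every bad node has a bad premise, which is impossible in a finite acyclic graph. Let $\beta$ show that $v$ is bad. We may assume that it assigns at most $wT$ variables.
\begin{itemize}
\item The node is not an axiom. A safe extension of $\beta$ along the tree of (E1) would force a disjunction of rejected atoms to be true.
\item For a repetition, $\beta$ shows that the premise is bad.
\item For a cut on $C$, extend $\beta$ along the tree for $[C]$. The extension rejects $C$ or $\neg C$.
\item For a $\tbv$-inference with minor formula $B$, extend $\beta$ along the tree of (E2) and the tree for $[B]$. The extension rejects $B$.
\item For a $\tbw$-inference with principal formula $\tbw X$, extend $\beta$ along the tree of (E3) for $\tbv\neg X$. This forces $[B]=0$ for some $B\in X$. Extending along the tree for $[B]$, we reject $B$.\qedhere
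\end{itemize}
\end{proof}

\begin{Th}\label{th:hierarchy}
For every $r\ge0$ there is $\varepsilon>0$ such that for large $n$ the $3$-CNF $F_{r+1}(n)$ has a refutation of rank at most $r+1$ and size $n^{O(1)}$, while every refutation of rank at most $r$ has size at least $n^{\varepsilon n}$. The lower bound also holds for $\lfloor\varepsilon n\rfloor$-local refutations.
\end{Th}
\begin{proof}
The upper bound is Corollary~\ref{cor:easy}. Suppose there is an $\lfloor\varepsilon n\rfloor$-local refutation of rank at most $r$ and size below $n^{\varepsilon n}$. Corollary~\ref{cor:pack} gives one of rank at most $r+1$, width $O(1)$ and size $n^{O(\varepsilon n)}$, with constants independent of $\varepsilon$. For small $\varepsilon$ this contradicts Proposition~\ref{prop:narrow}.
\end{proof}

We can now match Theorem~\ref{th:upper}.

\begin{Th}\label{th:lower}
Let $r\ge0$ and $k\ge2$. There is a constant $c$ such that the following hold for all large $h$.
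\begin{enumerate}
\item For some $s$, there is a $3$-CNF with an $s$-bounded refutation of rank at most $r+k$, height at most $h$ and width at most $c$, which has no $\frac1c\,2_{k-2}(h-c)\cdot s$-bounded refutation of rank at most $r$.
\item Let $k\ge3$. For some $s$, there is a $3$-CNF with a refutation obeying the same four bounds, which has no $s'$-bounded refutation of rank at most $r$ and width at most $s'$, where $s'=2_{k-1}(h-c)\cdot s$.
\end{enumerate}
\end{Th}
\begin{proof}
Fix $i,j\ge0$. For a sufficiently large integer $c_1$ put
\[
n=\lfloor2_i(h-c_1)/c_1\rfloor,\qquad s=\lceil c_1\log n\rceil.
\]
Start from the refutation of $F_j(n)$ in Corollary~\ref{cor:easy}. Apply Corollary~\ref{cor:pack} if $i=0$, and Proposition~\ref{prop:jump} if $i\ge1$. We obtain an $s$-bounded refutation of rank at most $j+1+i$, height at most $h$ and width $O(1)$.

For (1) take $j=r+1$ and $i=k-2$. By Theorem~\ref{th:hierarchy}, the logarithm of the size of a refutation of rank at most $r$ is at least $\varepsilon n\log n=\Omega(2_{k-2}(h-c_1)\cdot s)$.

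For (2) take $j=r$ and $i=k-1$. If there were a refutation as described, Proposition~\ref{prop:narrow} with $w=t=s'$ would give $s'\ge\sqrt{\gamma n}$. But for $k\ge3$ and $c\ge c_1+2$ we have $2_{k-1}(h-c)\le2_{k-1}(h-c_1)^{1/4}$, and hence $s'=O(n^{1/4}\log n)$.
\end{proof}

When the construction of~\cite{AB} starts from a derivation of constant width, the number of formulae in a sequent is linear in the length of its notation. By part (2), no construction with this property can lower their tower of exponentials.

\section{Bounded Arithmetic}

Let $\rT^i_2(\alpha)$ be Buss' theory of induction for $\Sigma^b_i$-formulae with an uninterpreted predicate $\alpha$. We use the Paris--Wilkie translation in the following standard form; see~\cite{PW,B04}. Let $i\ge1$, let $\psi$ be sharply bounded, and suppose that $\rT^i_2(\alpha)$ proves $(\forall m)(\exists y\le b(m))\psi(m,y)$ for a term $b$. Then for each $m$ there is a derivation of $\emptyset$ of rank at most $i$, height $(\log m)^{O(1)}$ and size $2^{(\log m)^{O(1)}}$. Its atoms are decision trees of depth $(\log m)^{O(1)}$ in the bits of $\alpha$. Its axioms are the atoms $\neg\psi(m,y)$ for $y\le b(m)$, and tautological sets of atoms. We can take these sets to have at most three members, by using cuts on their partial disjunctions, which are again atoms.

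\begin{Th}\label{th:BA}
For every $i\ge2$ there is a $\forall\Sigma^b_1(\alpha)$-sentence which is provable in $\rT^{i+1}_2(\alpha)$ and not in $\rT^i_2(\alpha)$.
\end{Th}
\begin{proof}
We use a reflection principle, as in~\cite{ST}. Given $m$, read $\alpha$ as a collection of tables indexed by numbers below $m$. They describe a $3$-CNF, an assignment to its variables, and a refutation of rank at most $i-1$. For each formula the tables give its rank, its connective or literal, its negation, and its immediate sub-formulae. For each node they give its sequent, its inference, and pointers to its premises, which must be earlier nodes. Sets are given by membership bits. That the refutation is correct, and that the assignment satisfies each clause, is a bounded universal statement about a sharply bounded condition. Let $\mathrm{Rfn}$ be the $\forall\Sigma^b_1(\alpha)$-sentence saying that for every $m$ one of these conditions fails.

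Truth of a formula of rank at most $i-1$ is $\Sigma^b_{i-1}(\alpha)$ or $\Pi^b_{i-1}(\alpha)$, according to its connective. So truth of a sequent is $\Sigma^b_i(\alpha)$, and truth of the first $a$ sequents is $\Pi^b_{i+1}(\alpha)$. If all conditions held, induction on $a$ would show that the empty sequent is true. Thus $\rT^{i+1}_2(\alpha)$ proves $\mathrm{Rfn}$.

Suppose $\rT^i_2(\alpha)$ proves $\mathrm{Rfn}$. The translation and Lemma~\ref{lem:two} give derivations of $\emptyset$ of rank at most $i-2$ and size $2^{(\log m)^{O(1)}}$. Choose $m=n^{O(1)}$ and fix the tables to describe $F_{i-1}(n)$ and its refutation from Corollary~\ref{cor:easy}, leaving only the assignment free. Each axiom $\neg\psi(m,y)$ becomes true or becomes a clause of $F_{i-1}(n)$. We obtain a $(\log n)^{O(1)}$-local refutation of $F_{i-1}(n)$ of rank at most $i-2$ and size $2^{(\log n)^{O(1)}}$. This contradicts Theorem~\ref{th:hierarchy}.
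\end{proof}

\end{document}
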